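\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{paralist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{assumptionabc}{Assumption}[assumption]
\renewcommand{\theassumptionabc}{\theassumption.\alph{assumptionabc}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Attractors and Statistics of Biased Stochastic Gradient Search}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
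{\bfseries Abstract.}
The ODE method confines the limit points of a biased stochastic gradient search, or of any Robbins--Monro algorithm, to the chain-recurrent set of the mean field. It does not say which recurrent sets and which invariant measures the algorithm selects. A selection principle is proved here for all step sizes $n^{-a}$, $0<a\le1$, every initial point, and non-degenerate noise that may be discrete or Markovian. The limiting occupation measures satisfy Pesin's entropy inequality along every dominated splitting, and they are Gibbs $u$-states on partially hyperbolic sets. For $C^\infty$ mean fields, an entropy inequality holds with no assumption on the dynamics. In the Axiom~A case, bounded iterates converge almost surely to an attractor and their time averages converge to its Sinai--Ruelle--Bowen measure. For gradient search with a small smooth bias, convergence to a vicinity of the local minima is proved under a spectral gap condition, and is shown to fail without it, even at strict saddles. The results are applied to policy-gradient learning.

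\smallskip
{\bfseries Keywords.}
Stochastic gradient search, biased gradient estimation, avoidance of traps, occupation measures, SRB measures, Yomdin theorem, reinforcement learning.

\smallskip
{\bfseries AMS Subject Classification.}
Primary 62L20; Secondary 37C40, 37D30, 90C15.
\end{quote}

\section{Introduction}

The gradient estimators used in reinforcement learning, adaptive Monte Carlo sampling and system identification are often biased. A stochastic gradient search built on such an estimator tracks the vector field $h=-\nabla f-\eta$, where $f$ is the objective function and $\eta$ is the bias. Tadi\'c and Doucet \cite{TD} showed that the iterates end up near the stationary points of $f$, and they bounded the distance in terms of the size of $\eta$. Their bounds leave open whether these stationary points are minima, and what the iterates do once they are there.

These questions lie outside the theory of gradient flows. If $f(x,y)=\|y\|^2/2$ and $\eta(x,y)=-\eps(b(x),0)$, the motion along the set of minima is $dx/dt=\eps b(x)$. An arbitrarily small bias can therefore produce any dynamics. This leads to a basic problem of stochastic approximation: among the recurrent sets and the invariant measures of the mean field, which ones does the algorithm select?

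The ODE method gives necessary conditions. The limit set is chain-recurrent \cite{B96,B99}, and the limits of the occupation measures are invariant \cite{BS,Kat}. Results on the avoidance of traps exclude unstable equilibria, unstable periodic orbits and normally repelling sets \cite{Pem,BD,BH,B99,BF,RT}. This settles the problem for Morse--Smale fields \cite{BH}. These results do not exclude a horseshoe. Nor do they identify the time averages on a chaotic attractor, which carries uncountably many ergodic measures.

This paper shows that noise makes the algorithm obey the statistical laws of Lebesgue-typical orbits. This is so although the initial point may be fixed, the noise may take finitely many values, and its effect vanishes in the limit. Three such laws are proved, for mean fields of class $C^1$, $C^2$ and $C^\infty$. The last one needs no hypothesis on the dynamics. They solve the selection problem for Axiom~A fields, and they give conditions under which a biased search approaches the local minima. The proofs rest on a comparison principle: an event that has exponentially small Lebesgue measure for all small non-autonomous perturbations of the flow almost surely occurs only finitely often along the algorithm.

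Section \ref{s:main} contains the main results, and Section \ref{s:markov} extends them to Markovian dynamics. Sections \ref{s:rl} and \ref{s:trap} give two examples: policy-gradient learning, and a trap made of strict saddles. The comparison principle is established in Section \ref{s:comp}. The remaining proofs occupy Sections \ref{s:ent}--\ref{s:pex}.

\section{Main Results}\label{s:main}

We study the recursion
\begin{equation}\label{alg}
\theta_{n+1}=\theta_n+\alpha_n\big(h_n(\theta_n)+\xi_n\big),\qquad h_n=-\nabla f-\eta_n,\qquad n\ge0 .
\end{equation}
Here $f:\R^d\to\R$ is the objective function, the $\alpha_n$ are positive numbers, and the deterministic maps $\eta_n:\R^d\to\R^d$ describe the bias. The iterate $\theta_n$ is $\F_n$-measurable and the noise $\xi_n$ is $\F_{n+1}$-measurable, for some filtration $\{\F_n\}$. The fields $h_n$ will converge to a mean field $h=-\nabla f-\eta$. Since $\eta$ is arbitrary, (\ref{alg}) is a general Robbins--Monro algorithm.

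Put $\gamma_n=\sum_{i<n}\alpha_i$ and $a(n,t)=\max\{k\ge n:\gamma_k-\gamma_n\le t\}$. The occupation measures are
\[
\mu_n=\frac1{\gamma_n}\sum_{i<n}\alpha_i\delta_{\theta_i},
\]
and $\mathcal L$ is the random set of their weak limit points. Let $\Lambda=\{\sup_n\|\theta_n\|<\infty\}$. For a compact set $Q$, let $\Lambda_Q$ be the event that $\theta_n\in Q$ for all large $n$. We write $\theta_n\to K$ for $\dist(\theta_n,K)\to0$.

The flow of $d\theta/dt=h(\theta)$ is denoted by $\phi_t$, and its chain-recurrent set by $\mathcal R$. The Kolmogorov--Sinai entropy of a map $g$ with respect to $\mu$ is $\Ent(\mu,g)$, and $\Ent(\mu)=\Ent(\mu,\phi_1)$.

Let $K$ be a compact invariant set. A \emph{dominated splitting} on $K$ is a continuous $D\phi_t$-invariant decomposition $\R^d=E^-(x)\oplus E^+(x)$, $x\in K$, with constant $\ell=\dim E^+\ge1$, such that for some $t>0$
\[
\|D\phi_t|_{E^-(x)}\|\;\|(D\phi_t|_{E^+(x)})^{-1}\|\le1/2\qquad\text{for all }x\in K .
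\]
The case $E^-=\{0\}$ is allowed. The rate of volume expansion along $E^+$ is
\[
\chi(x)=\frac d{dt}\Big|_{t=0}\log\big|\det D\phi_t|_{E^+(x)}\big| .
\]
For an invariant measure $\mu$, $\int\chi\,d\mu$ is the mean sum of the $\ell$ largest Lyapunov exponents.

The set $K$ is \emph{partially hyperbolic} if, in addition, $\|(D\phi_t|_{E^+})^{-1}\|\le1/2$ on $K$ for some $t>0$. Each $x\in K$ then has a strong unstable manifold $W^u(x)$, tangent to $E^+(x)$. A \emph{Gibbs $u$-state} is an invariant probability measure on $K$ with absolutely continuous conditional measures along these manifolds. In other words, it is a mixture of measures each of which has a density with respect to the volume of one strong unstable manifold.

The assumptions are as follows.

\begin{assumption}\label{a:step}
$\limsup_n|\alpha_{n+1}^{-1}-\alpha_n^{-1}|<\infty$, and $\sum_n\alpha_n^{1+q/2}<\infty$ for some $q>2$.
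\end{assumption}

\begin{assumption}\label{a:noise}
$\xi_n=\zeta_n+\rho_n$, where both terms are $\F_{n+1}$-measurable and $E(\zeta_n|\F_n)=0$. There is a continuous map $\Gamma$ from $\R^d$ to the positive definite matrices such that, almost surely on $\Lambda$, we have $\sup_nE(\|\zeta_n\|^q|\F_n)<\infty$ and, for each $t>0$,
\begin{align}
&\lim_{n\to\infty}\ \max_{n\le j<a(n,t)}\Big\|\sum_{i=n}^j\alpha_i\big(E(\zeta_i\zeta_i^T|\F_i)-\Gamma(\theta_i)\big)\Big\|=0,\label{cov}\\
&\lim_{n\to\infty}\ \alpha_n^{-1/2}\max_{n\le j<a(n,t)}\Big\|\sum_{i=n}^j\alpha_i\rho_i\Big\|=0.\label{rem}
\end{align}
\end{assumption}

\refstepcounter{assumption}
\begin{assumptionabc}\label{a:c1}
$h_n$ and $h$ are $C^1$, and $h_n\to h$ in $C^1$ on compact sets.
\end{assumptionabc}
\begin{assumptionabc}\label{a:c2}
$h_n$ and $h$ are $C^2$, and $h_n\to h$ in $C^2$ on compact sets.
\end{assumptionabc}
\begin{assumptionabc}\label{a:cinf}
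$h_n$ and $h$ are $C^\infty$, and $h_n\to h$ in $C^\infty$ on compact sets.
\end{assumptionabc}

Assumption \ref{a:step} implies $\alpha_n\to0$ and $\gamma_n\to\infty$. It holds for $\alpha_n=c(n+1)^{-a}$ with any $a\in(0,1]$, provided $q>\max\{2,2/a-2\}$. Assumption \ref{a:noise} is an averaged form of the covariance condition in \cite{BF}. It requires no density, and it covers Markovian noise (Section \ref{s:markov}). Assumptions \ref{a:c1}--\ref{a:cinf} allow a persistent bias, and also a bias that is removed at an arbitrarily slow rate.

\begin{theorem}\label{t:main}
Let Assumptions \ref{a:step} and \ref{a:noise} hold, and let $K$ be a compact invariant set.
\begin{compactenum}[(i)]
\item Suppose that Assumption \ref{a:c1} holds and that $K$ has a dominated splitting. Then, almost surely on $\{\theta_n\to K\}$, every $\mu\in\mathcal L$ satisfies
\begin{equation}\label{pesin}
\Ent(\mu)\ge\int\chi\,d\mu .
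\end{equation}
\item Suppose that Assumption \ref{a:c2} holds and that $K$ is partially hyperbolic. Then, almost surely on $\{\theta_n\to K\}$, every $\mu\in\mathcal L$ is a Gibbs $u$-state whose support is a union of strong unstable manifolds. In particular, $P(\theta_n\to K)=0$ unless $K$ contains an entire strong unstable manifold.
\item Suppose that Assumption \ref{a:cinf} holds. Then, almost surely on $\Lambda$, there are matrices $B_n=Dh(\theta_n)+o(1)$ with the following properties. The products $M_n=(I+\alpha_{n-1}B_{n-1})\cdots(I+\alpha_0B_0)$ are invertible. Along any subsequence on which $\mu_n\to\mu$, their singular values $s_i(M_n)$ satisfy
\begin{equation}\label{yom}
\limsup\frac1{\gamma_n}\sum_{i=1}^d\log^+s_i(M_n)\le\Ent(\mu).
\end{equation}
\end{compactenum}
\end{theorem}

Theorem \ref{t:main} is proved in Sections \ref{s:comp}--\ref{s:gibbs}. All three parts express one principle: the algorithm sustains an instability only if it is matched by entropy. An unstable equilibrium has instability and no entropy, so each part excludes it.

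\begin{remark}
The Lyapunov exponents of $\mu$ cannot replace the left side of (\ref{yom}). Consider a planar field with an attracting homoclinic figure eight at a hyperbolic saddle. With Gaussian noise, the iterates converge to it with positive probability. Its only invariant measure sits at the saddle, and has zero entropy and a positive exponent. The same example shows that (\ref{pesin}) needs domination on the limit set, and not just on the support of $\mu$.
\end{remark}

\begin{remark}
Part (i) applies to singular-hyperbolic attractors in $\R^3$, such as the Lorenz attractor \cite{Tuc}, with $E^+$ the area-expanding bundle. By Ruelle's inequality, each ergodic measure $\nu$ on the attractor has $\Ent(\nu)\le\int\chi\,d\nu$, and the inequality is strict at equilibria. So (\ref{pesin}) forces Pesin's formula for almost every ergodic component of $\mu$. If $h$ is $C^2$, these components are SRB measures by \cite{LY}.
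\end{remark}

A \emph{basic set} is a hyperbolic equilibrium, or a compact, transitive, locally maximal hyperbolic set in which periodic orbits are dense. If $h$ is $C^2$, a basic set $\mathcal A$ that is an attractor carries a Sinai--Ruelle--Bowen (SRB) measure $\mu_{\mathcal A}$. This measure gives the time averages of Lebesgue-almost every orbit in the basin of $\mathcal A$ \cite{BR}.

\begin{theorem}\label{t:axiom}
Let Assumptions \ref{a:step}, \ref{a:noise} and \ref{a:c2} hold, and let $\mathcal R$ be a disjoint union of finitely many basic sets. Then, almost surely on $\Lambda$, the limit set of $\{\theta_n\}$ equals one of the attractors $\mathcal A$, and $\mu_n\to\mu_{\mathcal A}$. If $\alpha_n=c(n+1)^{-a}$ with $a<1$, then also
\[
\lim_{n\to\infty}\frac1n\sum_{i<n}\psi(\theta_i)=\int\psi\,d\mu_{\mathcal A}\qquad\text{for every continuous }\psi .
\]
\end{theorem}

In this case the asymptotic bias is determined exactly. For instance, $\limsup_n\|\nabla f(\theta_n)\|=\max_{\mathcal A}\|\nabla f\|$, and the long-run average of $f(\theta_n)$ is $\int f\,d\mu_{\mathcal A}$. Given the attractor, neither depends on the law of the noise.

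We now return to a small bias. Let $\mathcal S$ and $\mathcal M$ be the sets of stationary points and of local minima of $f$. Let $\lambda_1\le\dots\le\lambda_d$ be the eigenvalues of $\nabla^2f$, with $\lambda_{d+1}=\infty$. Fix a compact set $Q$, and let $Q'$ be its closed $1$-neighbourhood.

\begin{assumption}\label{a:gap}
$f$ is real-analytic, and $\mathcal S\cap Q'$ is a disjoint union of finitely many compact sets. Each of them either lies in $\mathcal M$, or satisfies $\lambda_\ell<\min\{0,\lambda_{\ell+1}\}$ at all of its points for some fixed $\ell$.
\end{assumption}

This assumption holds for every analytic Morse--Bott function. It does not require $\mathcal S$ to be a manifold.

\begin{theorem}\label{t:grad}
Let Assumptions \ref{a:step} and \ref{a:noise} hold.
\begin{compactenum}[(i)]
\item Let $f$ be $C^\infty$, let Assumption \ref{a:cinf} hold, and let $\eps>0$. If $\eta$ lies in a $C^\infty(Q')$-neighbourhood of zero that depends only on $f,Q,\eps$, then the products in Theorem \ref{t:main}(iii) satisfy $\limsup_n\gamma_n^{-1}\log\|M_n\|\le\eps$ almost surely on $\Lambda_Q$.
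\item Let Assumptions \ref{a:c2} and \ref{a:gap} hold. There are $\eps_Q,L_Q,r_Q>0$, depending only on $f$ and $Q$, such that $\|\eta\|_{C^1(Q')}\le\eps_Q$ implies
\[
\limsup_{n\to\infty}\dist(\theta_n,\mathcal M)\le L_Q\big(\sup\nolimits_Q\|\eta\|\big)^{r_Q}\qquad\text{almost surely on }\Lambda_Q .
\]
\end{compactenum}
\end{theorem}

Theorems \ref{t:axiom} and \ref{t:grad} are proved in Section \ref{s:cons}. Part (ii) replaces $\mathcal S$ by $\mathcal M$ in the distance bound of \cite{TD}. Section \ref{s:trap} shows that the gap cannot be dropped. Part (i) is the second-order information that survives without it.

The closest results in stochastic approximation are the non-convergence theorems of \cite{Pem,BD,BH,B99,BF,RT}; see also \cite{QMMZ} for strict saddles. For sets other than equilibria, these theorems use a locally invariant submanifold that contains the set and repels nearby orbits. Theorem \ref{t:main} needs no such manifold, and it also describes the sets that are not avoided. On the other hand, several of those works allow degenerate noise or an irregular covariance, which Assumption \ref{a:noise} does not. For constant step sizes, Bena\"im \cite{B98} showed that stationary laws concentrate on attractors as the step tends to zero.

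The three conclusions of Theorem \ref{t:main} are modelled on theorems about Lebesgue-almost every orbit of a fixed diffeomorphism. These are \cite{CCE,CYZ} for Part (i), \cite{PS,Dol,BDV} for Part (ii), and \cite{Bur} for Part (iii). Zero-noise limits of stationary measures, for perturbations with densities, are treated in \cite{Kif,CY}. The volume estimates of Sections \ref{s:ent} and \ref{s:gibbs} adapt the methods of these works to non-autonomous perturbations. The Gaussian approximation over windows of unit length is used in \cite{BF}. The new ingredient is Proposition \ref{p:comp}, which joins infinitely many windows at a subexponential cost and so makes volume estimates applicable to the algorithm.

\section{Stochastic Gradient Search with Markovian Dynamics}\label{s:markov}

Consider
\begin{equation}\label{malg}
\theta_{n+1}=\theta_n+\alpha_nH(\theta_n,Z_{n+1}),\qquad P(Z_{n+1}\in B\,|\,\F_n)=\Pi_{\theta_n}(Z_n,B),
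\end{equation}
where $\theta_0,Z_0$ are deterministic and $-H(\theta_n,Z_{n+1})$ is a biased estimator of $\nabla f(\theta_n)$. Write $(\Pi U)(\theta,z)=\int U(\theta,z')\,\Pi_\theta(z,dz')$.

\begin{assumption}\label{a:m1}
For each compact $Q$ there is a Borel set $\mathcal Z_Q\ni Z_0$ such that $\Pi_\theta(z,\mathcal Z_Q)=1$ for all $\theta\in Q$, $z\in\mathcal Z_Q$.
\end{assumption}

Call a Borel function $U(\theta,z)$ \emph{regular with mean} $\bar U(\theta)$ if $U-\bar U=\tilde U-\Pi\tilde U$ for a Borel function $\tilde U$ such that, on each $Q\times\mathcal Z_Q$, the functions $U,\tilde U$ are bounded and $\tilde U,\Pi\tilde U$ are Lipschitz in $\theta$, uniformly in $z$.

\begin{assumption}\label{a:m2}
$H$ is regular with mean $h=-\nabla f-\eta$. The function $\mathsf C=\Pi(\tilde H\tilde H^T)-(\Pi\tilde H)(\Pi\tilde H)^T$ is regular, and its mean $\Gamma$ is continuous and positive definite.
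\end{assumption}

These are Poisson equation conditions of the type introduced by M\'etivier and Priouret \cite{BMP}. The matrix $\Gamma(\theta)$ is the asymptotic covariance of the estimator.

\begin{theorem}\label{t:markov}
Under Assumptions \ref{a:step}, \ref{a:m1} and \ref{a:m2}, recursion (\ref{malg}) has the form (\ref{alg}) with $h_n=h$ and satisfies Assumption \ref{a:noise}. Hence Theorems \ref{t:main}--\ref{t:grad} apply to it under their respective conditions on $h$ and $f$.
\end{theorem}

The proof is in Section \ref{s:pmarkov}.

\section{Example 1: Reinforcement Learning}\label{s:rl}

Take a Markov decision process with finitely many states $x$ and actions $y$, transition probabilities $p(x'|x,y)$, cost $c(x,y)$ and randomized policy $\pi_\theta(y|x)$. Let $f(\theta)$ be the long-run average cost, and let $s_\theta(x,y)=\nabla_\theta\log\pi_\theta(y|x)$. The policy-gradient algorithm of Baxter and Bartlett \cite{BB}, with discount factor $\lambda\in[0,1)$, is
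\begin{equation}\label{pg}
w_{n+1}=\lambda w_n+s_{\theta_n}(x_{n+1},y_{n+1}),\qquad
\theta_{n+1}=\theta_n-\alpha_n\big(c(x_{n+1},y_{n+1})w_{n+1}+\varsigma u_{n+1}\big).
\end{equation}
Here $x_{n+1}\sim p(\cdot|x_n,y_n)$ and $y_{n+1}\sim\pi_{\theta_n}(\cdot|x_{n+1})$, and the initial values are deterministic. We have added an optional perturbation of size $\varsigma\ge0$, in which the $u_n$ are independent and uniform on $\{-1,1\}^d$.

\begin{assumption}\label{a:rl}
$\pi_\theta(y|x)$ is positive and real-analytic in $\theta$, and the state chain is irreducible and aperiodic for each $\theta$. Either $\varsigma>0$, or the asymptotic covariance of $c(x_n,y_n)w_n$ is positive definite for each fixed $\theta$.
\end{assumption}

\begin{theorem}\label{t:rl}
Under Assumptions \ref{a:step} and \ref{a:rl}, algorithm (\ref{pg}) satisfies Assumptions \ref{a:noise} and \ref{a:cinf} for every $\lambda\in[0,1)$. If Assumption \ref{a:gap} also holds, there are $\lambda_Q<1$ and $L_Q,r_Q>0$ such that for all $\lambda\in[\lambda_Q,1)$
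\[
\limsup_{n\to\infty}\dist(\theta_n,\mathcal M)\le L_Q(1-\lambda)^{r_Q}\qquad\text{almost surely on }\Lambda_Q .
\]
\end{theorem}

The proof is in Section \ref{s:pex}. The corresponding result in \cite{TD} bounds the distance to $\mathcal S$. It needs no condition on the covariance, but it does not separate minima from maxima or saddles.

\section{Example 2: A Trap Made of Strict Saddles}\label{s:trap}

Write $\theta=(u_1,u_2,x,y)\in\R^4$. Let $b(s)=4s^2-4s-1$ and
\[
f(\theta)=(u_1^2+u_2^2-1)^2+b(u_1)x^2+b(-u_1)y^2,\qquad\eta_n(\theta)=\eps\,(u_2,-u_1,0,0).
\]
Let $K$ be the circle $\{u_1^2+u_2^2=1,\ x=y=0\}$.

\begin{proposition}\label{p:trap}
Every point of $K$ is a stationary point of $f$ with $\lambda_1\le-2$. Nevertheless, if the $\xi_n$ are independent standard Gaussian vectors and $\alpha_n=(n+1)^{-a}$ with $a\in(0,1]$, then $P(\theta_n\to K)>0$ for every $\eps>0$.
\end{proposition}

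The proof is in Section \ref{s:pex}. An arbitrarily small linear bias thus keeps the search away from all local minima with positive probability. The two lowest eigenvalues of the Hessian cross along $K$, and the bias carries the iterates through the crossings.

\section{A Comparison Principle}\label{s:comp}

In this section $p\in\{1,2,\infty\}$ is the order of smoothness in force. The letter $C$ denotes deterministic constants that do not depend on the time indices.

We first localize. For an integer $b$, let $T_b$ be the first $n$ at which $\|\theta_n\|>b$ or $E(\|\zeta_n\|^q|\F_n)>b$. Up to a null set, $\Lambda$ is the increasing union of the events $\{T_b=\infty\}$. Fix $b$ so large that the ball of radius $b$ contains $K$. Multiply $h_n$ and $h$ by a smooth compactly supported function equal to $1$ on the ball of radius $b+1$, and compose $\Gamma$ with the projection onto that ball. For $n\ge T_b$, replace $\rho_n$ by $0$, and replace $\zeta_n$ by $\Gamma(\theta_n)^{1/2}$ times an independent vector of random signs. On $\{T_b=\infty\}$ the iterates are unchanged. So, in Sections \ref{s:comp}--\ref{s:gibbs}, we may assume the following:
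\begin{compactitem}
\item $h_n$ and $h$ vanish outside a fixed ball;
\item $\Gamma$ is bounded, uniformly continuous and uniformly positive definite;
\item $E(\|\zeta_n\|^q|\F_n)\le C$, and (\ref{cov}), (\ref{rem}) hold almost surely.
\end{compactitem}
All $C^s$ norms are then taken over $\R^d$.

Put $n_k=\min\{n:\gamma_n\ge k\}$, $X_k=\theta_{n_k}$ and $\eps_k=\alpha_{n_k}^{1/2}$. Only large $k$ are considered. The $k$-th \emph{window} is $n_k\le i<n_{k+1}$, and sums over $i$ run over this window unless stated otherwise. Assumption \ref{a:step} gives $|\log\alpha_{n+1}-\log\alpha_n|\le C\alpha_n$. Hence, within a window, $\alpha_i/\eps_k^2$ is bounded above and below and has bounded total variation. It follows that $\sum_k\eps_k^q<\infty$.

For $x\in\R^d$, define the noiseless iterates by $x_{n_k}=x$ and $x_{i+1}=x_i+\alpha_ih_i(x_i)$. Set $\Phi_k(x)=x_{n_{k+1}}$ and
\[
J_i(x)=\frac{\partial x_{n_{k+1}}}{\partial x_{i+1}},\qquad
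\Sigma_k(x)=\eps_k^{-2}\sum_i\alpha_i^2J_i(x)\Gamma(x_i)J_i(x)^T .
\]
The convergence of Euler's method, applied to the ODE and its variational equations, gives $\|\Phi_k-\phi_1\|_{C^s}\to0$ for every finite $s\le p$. The matrices $J_i$ and $J_i^{-1}$ are bounded, and $\|J_i-J_{i-1}\|\le C\alpha_i$. So the maps $\Sigma_k$ are uniformly bounded, uniformly positive definite and uniformly equicontinuous.

We use Hunt's lemma repeatedly: if $|U_k|\le C$ and $U_k\to0$ almost surely, then $E(U_k|\F_{n_k})\to0$ almost surely.

\begin{lemma}\label{l:clt}
There are $\F_{n_{k+1}}$-measurable vectors $W_k$ with $E(\|W_k\|^q|\F_{n_k})\le C$ such that the following hold almost surely.
\begin{compactenum}[(i)]
\item $X_{k+1}=\Phi_k(X_k)+\eps_kW_k$ for all large $k$, and $\eps_kW_k\to0$.
\item $\max_{n_k\le i\le n_{k+1}}\|\theta_i-\phi_{\gamma_i-\gamma_{n_k}}(X_k)\|\to0$.
\item $E(e^{\mathrm iu^TW_k}|\F_{n_k})-e^{-u^T\Sigma_k(X_k)u/2}\to0$ for all $u\in\R^d$.
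\end{compactenum}
\end{lemma}

\begin{proof}
Take $x=X_k$, and put $\Delta_i=\theta_i-x_i$ and
\[
\beta_k=\eps_k^{-1}\max_{n_k\le j<n_{k+1}}\Big\|\sum_{i=n_k}^j\alpha_i\zeta_i\Big\|,\qquad
\beta_k'=\eps_k^{-1}\max_{n_k\le j<n_{k+1}}\Big\|\sum_{i=n_k}^j\alpha_i\rho_i\Big\| .
\]
Burkholder's inequality gives $E(\beta_k^q|\F_{n_k})\le C$. Since $\sum\eps_k^q<\infty$, we get $\eps_k\beta_k\to0$ almost surely. By (\ref{rem}), $\beta_k'\to0$ almost surely. Gronwall's inequality gives $\max_i\|\Delta_i\|\le C\eps_k(\beta_k+\beta'_k)$, and (ii) follows.

Let $\omega$ be a common bounded modulus of continuity of the maps $Dh_i$. Linearization gives
\[
\Delta_{n_{k+1}}=\sum_i\alpha_iJ_i(\zeta_i+\rho_i+e_i),\qquad\|e_i\|\le\|\Delta_i\|\,\omega(\|\Delta_i\|).
\]
Put $w_i=\eps_k^{-1}\alpha_iJ_i\zeta_i$ and $\hat W_k=\sum_iw_i$. Define $W_k=\Delta_{n_{k+1}}/\eps_k$ if $\beta_k'\le1$, and $W_k=\hat W_k$ otherwise. Summation by parts yields $\|\hat W_k\|\le C\beta_k$ and
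\[
\|W_k-\hat W_k\|\le C\min\{\beta_k',1\}+C(\beta_k+1)\,\omega\big(C\eps_k(\beta_k+1)\big).
\]
This proves the moment bound and (i). By the Cauchy--Schwarz inequality and Hunt's lemma, it also shows that $E(\|W_k-\hat W_k\|\,|\,\F_{n_k})\to0$.

Let $v_i=E(w_iw_i^T|\F_i)$ and $\hat\Sigma_k=\sum_iv_i$, which is bounded. By (\ref{cov}), summation by parts and $\max_i\|\Delta_i\|\to0$, we have $\hat\Sigma_k-\Sigma_k(X_k)\to0$ almost surely. For fixed $u$, Taylor's formula gives
\[
E\big(e^{\mathrm iu^Tw_i+u^Tv_iu/2}\,\big|\,\F_i\big)=1+O(\eps_k^{\min\{q,3\}}).
\]
The window has $O(\eps_k^{-2})$ terms, and the partial products of these exponentials are bounded. Telescoping gives $E(e^{\mathrm iu^T\hat W_k+u^T\hat\Sigma_ku/2}|\F_{n_k})\to1$. Hunt's lemma now gives (iii) for this $u$. The conditional characteristic functions are uniformly Lipschitz in $u$, so (iii) holds for all $u$ simultaneously.
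\end{proof}

Let $\tau\ge1$ be an integer. A family of Borel sets $A_N\subset(\R^d\times\R^{d\times d})^N$, $N\ge1$, is called \emph{$\tau$-thin} if there are a finite $s\le p$ and $\delta,c,C>0$ with the following property. For all $N$ and all maps $g_j$ with $\|g_j-\phi_\tau\|_{C^s}\le\delta$, the orbits $y_{j+1}=g_j(y_j)$ satisfy
\begin{equation}\label{thin}
\Leb\big\{y_0:\ (y_j,Dg_j(y_j))_{0\le j<N}\in A_N\big\}\le Ce^{-cN}.
\end{equation}

\begin{proposition}\label{p:comp}
On an extension of the probability space there are random points $Y_k$ and random maps $\Psi_k:\R^d\to\R^d$ with the following properties.
\begin{compactenum}[(i)]
\item Almost surely, $Y_k-X_k\to0$, $\|\Psi_k-\phi_1\|_{C^s}\to0$ for every finite $s\le p$, and $Y_{k+1}=\Psi_k(Y_k)$ for all large $k$.
\item Let $\{A_N\}$ be $\tau$-thin, and put $\Psi^\tau_j=\Psi_{(j+1)\tau-1}\circ\dots\circ\Psi_{j\tau}$. Almost surely, for each sufficiently large $m$, there are only finitely many $N$ such that
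\begin{equation}\label{event}
\big(Y_{j\tau},D\Psi_j^\tau(Y_{j\tau})\big)_{m\le j<m+N}\in A_N .
\end{equation}
\end{compactenum}
\end{proposition}

\begin{proof}
\emph{Smoothing.} Let $G_k$ be independent vectors, independent of the algorithm, with density $\prod_{l=1}^d(1-|v_l|)^+$. Let $\kappa_\sigma$ be the density of $\sigma G_k$. Its Fourier transform is integrable. Let $P_k$ be the conditional law of $W_k$ given $\F_{n_k}$, let $\varphi_\Sigma$ be the $N(0,\Sigma)$ density, and put $\varphi=\varphi_I$.

Let $S_k^{(j)}$ be the convolution of $\Sigma_k^{1/2}$ with a smooth probability density supported in the ball of radius $1/j$. Let $c_j$ bound the derivatives of $S_k^{(j)}$ of orders $0,\dots,j$, uniformly in $k$. By Lemma \ref{l:clt}, Fourier inversion and dominated convergence, for each $j$
\[
U_k^{(j)}=\big\|P_k*\kappa_{1/j}-\varphi_{\Sigma_k(X_k)}*\kappa_{1/j}\big\|_\infty+c_j\eps_k(1+\|W_k\|)\to0
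\]
almost surely as $k\to\infty$. Choose increasing integers $k_j$ with $P(\sup_{k\ge k_j}U_k^{(j)}>1/j)\le2^{-j}$. For $k_j\le k<k_{j+1}$, put $\sigma_k=1/j$, $S_k=S_k^{(j)}$ and $U_k=U_k^{(j)}$. Then $\sigma_k$ and $S_k$ are deterministic, $\sigma_k\to0$, $\|S_k-\Sigma_k^{1/2}\|_\infty\to0$, and $U_k\to0$ almost surely.

\emph{Construction.} Define
\begin{align*}
Y_k&=X_k+\sigma_{k-1}\eps_{k-1}G_{k-1},&
R_k&=\eps_k^{-1}\big(\Phi_k(X_k)-\Phi_k(Y_k)\big),\\
V_k&=S_k(Y_k)^{-1}(W_k+\sigma_kG_k+R_k),&
\Psi_k(y)&=\Phi_k(y)+\eps_kS_k(y)V_k .
\end{align*}
We have $\|R_k\|\le C\sigma_{k-1}$ and $\|V_k\|\le C(1+\|W_k\|)$. Moreover,
\[
\Psi_k(Y_k)=\Phi_k(X_k)+\eps_kW_k+\sigma_k\eps_kG_k,
\]
which equals $Y_{k+1}$ for large $k$. Together with $U_k\to0$, this proves (i). Note that $\Psi_k$ is a deterministic function of $V_k$.

Let $\mathcal G_k=\F_{n_k}\vee\sigma(G_j:j<k)$. Then $Y_k$ and $R_k$ are $\mathcal G_k$-measurable, and $V_k$ is $\mathcal G_{k+1}$-measurable. The conditional density of $V_k$ given $\mathcal G_k$ is
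\[
p_k(v)=\det S_k(Y_k)\;(P_k*\kappa_{\sigma_k})\big(S_k(Y_k)v-R_k\big).
\]
The matrices $\Sigma_k(X_k)$ stay in a compact set of positive definite matrices. Also, $U_k$, $\sigma_k$, $R_k$ and $S_k(Y_k)-\Sigma_k(X_k)^{1/2}$ all tend to zero. Hence
\begin{equation}\label{llt}
\|p_k-\varphi\|_\infty\to0\qquad\text{almost surely.}
\end{equation}
Since $E(\|V_k\|^2|\mathcal G_k)\le C$, the martingale law of large numbers gives a constant $C_1$ with
\begin{equation}\label{lln}
\limsup_{N\to\infty}\frac1N\sum_{k<N}\|V_k\|<C_1\qquad\text{almost surely.}
\end{equation}

\emph{Change of measure.} Let $s,\delta,c$ be as in (\ref{thin}). Choose $t>0$ with $tC_1\tau\le c/4$. Then choose $\vartheta>0$ with $\tau\vartheta\int e^{-t\|v\|}dv\le c/4$. Let $\Omega_m$ be the event that
\begin{compactitem}
\item $Y_{k+1}=\Psi_k(Y_k)$ and $p_k\le\varphi+\vartheta$ for all $k\ge m\tau$, and
\item $\|\Psi_j^\tau-\phi_\tau\|_{C^s}\le\delta$ for all $j\ge m$.
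\end{compactitem}
By (i) and (\ref{llt}), $\Omega_m$ increases to an event of probability one.

Fix $m$, and let $k$ range over $m\tau\le k<(m+N)\tau$. Let $E_N$ be the part of $\Omega_m$ on which (\ref{event}) holds and $\sum_k\|V_k\|\le C_1\tau N$. The density of $Y_{m\tau}$ is at most $D_m=(\sigma_{m\tau-1}\eps_{m\tau-1})^{-d}$. By successive conditioning, the joint law of $Y_{m\tau}$ and the $V_k$, restricted to the event that all $p_k\le\varphi+\vartheta$, has density at most $D_m\prod_k(\varphi(v_k)+\vartheta)$. Once the $v_k$ are fixed, the maps are fixed, so (\ref{thin}) bounds the integral over the initial point. Therefore
\begin{align*}
P(E_N)&\le D_mCe^{-cN}\int_{\sum_k\|v_k\|\le C_1\tau N}\prod_k\big(\varphi(v_k)+\vartheta\big)\,dv_k\\
&\le D_mCe^{-cN}e^{tC_1\tau N}\Big(1+\vartheta\int e^{-t\|v\|}dv\Big)^{\tau N}\le D_mCe^{-cN/2}.
\end{align*}
The Borel--Cantelli lemma and (\ref{lln}) give (ii).
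\end{proof}

\begin{lemma}\label{l:skel}
Almost surely on $\Lambda$, the following holds for every integer $\tau\ge1$. Suppose that $\mu_n\to\mu$ along a subsequence, and put $N=\lfloor\gamma_n/\tau\rfloor$. Then each limit point $\nu$ of $N^{-1}\sum_{j<N}\delta_{Y_{j\tau}}$ along this subsequence is $\phi_\tau$-invariant, is carried by the limit set of $\{\theta_n\}$, and satisfies
\[
\mu=\frac1\tau\int_0^\tau(\phi_t)_*\nu\,dt,\qquad\Ent(\nu,\phi_\tau)=\tau\,\Ent(\mu).
\]
\end{lemma}

\begin{proof}
Everything but the last identity follows from Lemma \ref{l:clt}(ii) and $Y_k-X_k\to0$. The measures $(\phi_t)_*\nu$ all have the same entropy under $\phi_\tau$. Entropy is affine under integration of measures, by Jacobs' theorem \cite[Theorem 8.4]{Wal}. So $\Ent(\nu,\phi_\tau)=\Ent(\mu,\phi_\tau)=\tau\Ent(\mu)$.
\end{proof}

\section{Proof of Parts (i), (iii) of Theorem \ref{t:main}}\label{s:ent}

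In this section $g=\phi_\tau$ for an integer $\tau$. Given maps $g_j$ close to $g$, we write $g^{(n)}=g_{n-1}\circ\dots\circ g_0$ and $y_n=g^{(n)}(y)$. The empirical measure of $(y_0,\dots,y_{N-1})$ is $N^{-1}\sum_j\delta_{y_j}$.

\begin{lemma}\label{l:count}
Let $U$ be compact and $r>0$. Let $\nu$ be a $g$-invariant probability measure on $U$, and let $b>\Ent(\nu,g)$. Then there are a weakly open set $\mathcal O\ni\nu$ and $\delta,C>0$ with the following property. For every $N$, the sequences $(y_j)_{j<N}$ in $U$ that satisfy $\|y_{j+1}-g(y_j)\|\le\delta$ and have empirical measure in $\mathcal O$ fall into at most $Ce^{bN}$ classes, such that two members of a class satisfy $\max_j\|y_j-y'_j\|\le r$.
\end{lemma}

\begin{proof}
Take a grid of cubes of diameter at most $r$ whose boundaries are $\nu$-null. Let $\mathcal P$ be the finite partition formed by the cubes that meet $U$ and the complement of their union. The classes will be the $\mathcal P$-itineraries.

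Let $H_m$ be the $\nu$-entropy of $\bigvee_{j<m}g^{-j}\mathcal P$, and fix $m$ with $H_m+2<mb$. Give each word $\mathbf a\in\mathcal P^m$ the probability
\[
\pi(\mathbf a)=\tfrac12\nu\Big(\bigcap_{j<m}g^{-j}\mathbf a_j\Big)+\tfrac12|\mathcal P|^{-m}.
\]
Let $I(z_0,\dots,z_{m-1})=-\log\pi(\mathbf a)$, where $\mathbf a$ is the itinerary of $(z_j)$. This function is bounded and non-negative. It is continuous at $\nu$-almost every segment $(y,gy,\dots,g^{m-1}y)$, and its integral over these segments is at most $H_m+\log2$. So it has a bounded Lipschitz majorant $\bar I$ with
\[
\int\bar I(y,\dots,g^{m-1}y)\,d\nu<H_m+1 .
\]
Let $\mathcal O$ be the set of measures that satisfy this inequality. For small $\delta$, the sequences in the lemma have $\bar I(y_j,\dots,y_{j+m-1})\le\bar I(y_j,\dots,g^{m-1}y_j)+1$. Hence
\[
\sum_{j=0}^{N-m}I(y_j,\dots,y_{j+m-1})\le N(H_m+2)<Nmb .
\]
For some residue of $j$ modulo $m$, the corresponding subsum is at most $Nb$. At most $e^{bN}$ strings of words have product probability at least $e^{-bN}$. So there are at most $m|\mathcal P|^{2m}e^{bN}$ itineraries.
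\end{proof}

\begin{proof}[Proof of Part (i)]
Choose $\tau$ so that the domination inequality holds for $g$. Extend $E^\pm$ continuously to a neighbourhood of $K$, and let $\pi^\pm_x$ be the projections of the splitting. Put
\[
\mathcal C_a(x)=\{v:\|\pi_x^-v\|\le a\|\pi_x^+v\|\},\qquad J(x)=\big|\det Dg|_{E^+(x)}\big| .
\]

Let $\nu$ be a $g$-invariant probability measure on $K$ with $\Ent(\nu,g)<\int\log J\,d\nu$. Choose $b>\Ent(\nu,g)$ and $\eps>0$ with $b+2\eps<\int\log J\,d\nu$. On $K$, $Dg$ maps $\mathcal C_a$ into $\mathcal C_{a/2}$. By compactness we can choose $a$, then a compact neighbourhood $U$ of $K$ and $r,\delta>0$, so that the following holds. Suppose that $\|g_j-g\|_{C^1}\le\delta$, that $y_j,y_{j+1}\in U$, and that $A$ is an average of values of $Dg_j$ on the ball $B(y_j,r)$. Then $A$ is invertible, it maps $\mathcal C_a(y_j)$ into $\mathcal C_a(y_{j+1})$, and its Jacobian on every $\ell$-plane in $\mathcal C_a(y_j)$ is at least $e^{-\eps}J(y_j)$.

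Apply Lemma \ref{l:count}, decreasing $\delta$ if necessary. Shrink $\mathcal O$ so that $\int\log J>b+2\eps$ for all its elements carried by $U$. Let $A_N$ be the condition that $y_0,\dots,y_{N-1}$ lie in $U$ and have empirical measure in $\mathcal O$.

Fix the maps $g_j$, a class, and an orbit $(y_j)$ in that class. Let $T$ be the set of initial points of the orbits in the class, and let $D$ be a plane parallel to $E^+(y_0)$. For distinct $z,z'\in D\cap T$, the mean value formula and induction show that $z_j-z'_j$ is a non-zero vector of $\mathcal C_a(y_j)$. So the map
\[
z\mapsto\pi^+_{y_{N-1}}(z_{N-1}-y_{N-1})
\]
is injective on $D\cap T$, and its image is bounded. The tangent planes also stay in the cones. Hence the Jacobian of this map is at least
\[
C^{-1}e^{-\eps N}\prod_{j<N}J(y_j)\ge C^{-1}e^{(b+\eps)N}.
\]
The area formula and Fubini's theorem give $\Leb(T)\le Ce^{-(b+\eps)N}$. Summing over the classes shows that $\{A_N\}$ is $\tau$-thin.

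By Proposition \ref{p:comp}, almost surely on $\{\theta_n\to K\}$, the empirical measures of $\{Y_{j\tau}\}$ have no limit point in $\mathcal O$. By the Lindel\"of property, countably many such sets $\mathcal O$ cover all the measures $\nu$ under consideration. So every limit point $\nu$ satisfies $\Ent(\nu,g)\ge\int\log J\,d\nu$. Since $\log J=\int_0^\tau\chi\circ\phi_t\,dt$ on $K$, Lemma \ref{l:skel} gives (\ref{pesin}).
\end{proof}

For Part (iii) we use Yomdin's reparametrization theorem \cite[Theorem 2.1]{Yom} (see also \cite{Gro}) in the following form. Let $\mathbb B_t$ be the ball of radius $t$ about the origin. Call a $C^s$ map $\sigma:[0,1]^\ell\to\mathbb B_2$ a \emph{chart} if its derivatives of orders $1,\dots,s$ are bounded by $1$. There is $C_s$, depending only on $s$ and $d$, with the following property. Let $\sigma$ be a chart, and let the derivatives of $G:\mathbb B_2\to\R^d$ of orders $1,\dots,s$ be bounded by $L\ge2$. Then $(G\circ\sigma)^{-1}(\mathbb B_1)$ is covered by the images of at most $C_sL^{3d/s}$ $C^s$ maps $\iota:[0,1]^\ell\to[0,1]^\ell$ for which $G\circ\sigma\circ\iota$ is a chart.

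\begin{proof}[Proof of Part (iii)]
\emph{The matrices.} Let $P_{k,i}$ be the product of the factors $I+\alpha_lDh(\theta_l)$ over $n_k\le l<i$. Both $P_{k,n_{k+1}}$ and $D\Psi_k(Y_k)$ equal $D\phi_1(X_k)+o(1)$. So, for large $k$, we can write $D\Psi_k(Y_k)=P_{k,n_{k+1}}e^{L_k}$ with $L_k\to0$. Take $k_0$ large, and put $B_i=0$ for $i<n_{k_0}$. For $k\ge k_0$ and $n_k\le i\le n_{k+1}$, put
\[
M_i=P_{k,i}\,e^{t_iL_k}M_{n_k},\qquad t_i=\frac{\gamma_i-\gamma_{n_k}}{\gamma_{n_{k+1}}-\gamma_{n_k}} .
\]
Then $M_{i+1}M_i^{-1}=I+\alpha_iB_i$ with $B_i=Dh(\theta_i)+o(1)$, and
\[
M_{n_k}=D\Psi_{k-1}(Y_{k-1})\cdots D\Psi_{k_0}(Y_{k_0}).
\]
Write $|M|_\wedge=\prod_i\max\{1,s_i(M)\}$. This is the largest factor by which $M$ expands volumes of any dimension.

\emph{The volume estimate.} Fix $\eps>0$, and let $L=2\exp(\tau\|Dh\|_\infty)$. Choose $s$ with $3d\|Dh\|_\infty/s<\eps$, and then $\tau$ with $C_sL^{3d/s}\le e^{\eps\tau}$. If $r$ is small and $\|g_j-g\|_{C^s}\le1$, the rescaled maps
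\[
x\mapsto r^{-1}\big(g_j(y_j+rx)-y_{j+1}\big)
\]
have derivatives of orders $1,\dots,s$ bounded by $L$. Let $D$ be an affine $\ell$-plane, and let $T=\{z:\|z_j-y_j\|\le r\text{ for }j<N\}$. Apply Yomdin's theorem $N-1$ times. It covers $D\cap T$ by at most $Ce^{\eps\tau N}$ pieces whose rescaled images under $g^{(N-1)}$ are parametrized by charts. By the area formula,
\[
\int_{D\cap T}\big|\det Dg^{(N-1)}|_D\big|\le Ce^{\eps\tau N}.
\]
Now $|M|_\wedge$ is at most a constant times one plus the sum of the Jacobians of $M$ on the coordinate subspaces. Integrating over the translates of these subspaces gives
\begin{equation}\label{tube}
\int_T|Dg^{(N-1)}(z)|_\wedge\,dz\le Ce^{\eps\tau N}.
\end{equation}

\emph{Conclusion.} Fix $b>0$ and a closed ball $U$. For a $g$-invariant $\nu$ on $U$ with $\Ent(\nu,g)<b\tau$, take $\mathcal O$ from Lemma \ref{l:count}. Let $A_N$ be the condition that $y_0,\dots,y_{N-1}$ lie in $U$, that their empirical measure is in $\mathcal O$, and that $|Dg^{(N-1)}(y_0)|_\wedge\ge e^{(b+2\eps)\tau N}$. By (\ref{tube}) and Markov's inequality, the volume in (\ref{thin}) is at most
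\[
Ce^{b\tau N}e^{\eps\tau N}e^{-(b+2\eps)\tau N}=Ce^{-\eps\tau N}.
\]
So $\{A_N\}$ is $\tau$-thin. Apply Proposition \ref{p:comp} for all rational $\eps,b$, all balls $U$ of integer radius about the origin, and countably many sets $\mathcal O$ covering the measures $\nu$ in question.

Suppose now that $\mu_n\to\mu$ along a subsequence and that $\Ent(\mu)<b$. By Lemma \ref{l:skel}, every further subsequence has a subsequence along which the empirical measures of $\{Y_{j\tau}\}$ converge to a point of one of these sets $\mathcal O$. Changing finitely many initial factors of $M_n$, or its factors over a bounded number of final windows, changes $\log|M_n|_\wedge$ by a bounded amount. Hence the left side of (\ref{yom}) is at most $b+2\eps$. Letting $b\downarrow\Ent(\mu)$ and $\eps\downarrow0$ completes the proof.
\end{proof}

\section{Proof of Part (ii) of Theorem \ref{t:main}}\label{s:gibbs}

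We keep the notation $g,g_j,g^{(n)},y_n,\pi_x^\pm,\mathcal C_a$ of Section \ref{s:ent}. Let $C_P\ge1$ bound the projections $\pi_x^\pm$ near $K$, and put $\beta=1/(16C_P)$. Choose $\tau$ so that, on $K$,
\[
\|(Dg|_{E^+})^{-1}\|\le\beta/2,\qquad\|Dg|_{E^-}\|\,\|(Dg|_{E^+})^{-1}\|\le\beta/2 .
\]
Given $R,B>0$, a \emph{plaque at $x$} is a graph
\[
D=\{x+v+w(v):v\in E^+(x),\ \|v\|\le R\},
\]
where $w$ takes values in $E^-(x)$, $w(0)=0$, $\|Dw\|\le1$ and $\Lip(Dw)\le B$. Put $r=R/(4C_P)$, and write $D[s]=\{y\in D:\|y-x\|\le s\}$. Volume on a plaque is denoted by $\vol$. The next lemma is Hadamard's graph transform.

\begin{lemma}\label{l:graph}
There are $B,R,\delta_0>0$ and a compact set $U_0$ containing the $2r$-neighbourhood of $K$ with the following property. Let $\|g'-g\|_{C^2}\le\delta_0$, let $D$ be a plaque at a point of $U_0$, and let $y\in D[2r]$ satisfy $y'=g'(y)\in U_0$. Then:
\begin{compactenum}[(i)]
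\item $g'(D)$ contains a plaque $D'$ at $y'$, and every point of $g'(D)$ within $2r$ of $y'$ lies in $D'$;
\item $g'$ expands distances on $D$ by a factor of at least $2$;
\item the logarithm of the Jacobian of $g'|_D$ is Lipschitz, with a uniform constant.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $D$ be the graph of $w$ at $x$, and let $\eps>0$. If $U_0$, $R$ and $\delta_0$ are small, then on $D$ the derivative $Dg'$ is within $\eps$ of a fixed map $A^-\oplus A^+$, where $A^\pm:E^\pm(x)\to E^\pm(y')$, $\|(A^+)^{-1}\|\le\beta$ and $\|A^-\|\|(A^+)^{-1}\|\le\beta$. Put
\[
\psi^\pm(v)=\pi^\pm_{y'}\big(g'(x+v+w(v))-y'\big).
\]
Then $D\psi^+=A^++O(\eps)$ and $D\psi^-=A^-Dw+O(\eps)$. For small $\eps$, $\psi^+$ is injective and its inverse has Lipschitz constant at most $L=2\|(A^+)^{-1}\|\le2\beta$. Since $\|\pi_x^+(y-x)\|\le R/2$, the image of $\psi^+$ contains the ball of radius $R$ about the origin.

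So $g'(D)$ is the graph of $w'=\psi^-\circ(\psi^+)^{-1}$, and $\|Dw'\|\le2\beta+O(\eps)\le1$. Furthermore,
\[
\Lip(Dw')\le L^2\big(\Lip(D\psi^-)+\Lip(D\psi^+)\big)\le\big(4\beta^2+O(\eps)\big)B+C,
\]
where $C$ depends only on $g$ and $C_P$. This is at most $B$ if $B=2C$ and $\eps$ is small. Part (i) follows. Distances on $D$ are expanded by at least $1/(4\beta C_P)\ge2$, which is (ii). Part (iii) holds because $Dg'$ and the tangent plane of $D$ are Lipschitz, and the Jacobian is bounded below.
\end{proof}

We take $R$ so small that the chords of a plaque lie in $\mathcal C_2(z)$ for each of its points $z\in K$. The strong unstable manifold theorem \cite{HPS} provides the following facts. For $x\in K$, $W^u(x)$ consists of the points $y$ such that $g^{-j}y-g^{-j}x$ tends to zero and lies in $\mathcal C_2(g^{-j}x)$ for all large $j$. It contains a plaque $W(x)$ at $x$ that depends continuously on $x$. Finally, $\phi_t(W^u(x))=W^u(\phi_tx)$, and $W^u(x)$ is the union of the sets $g^n(W(g^{-n}x)[r/2])$.

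Assume from now on that $\|g_j-g\|_{C^2}\le\delta_0$. Let $D$ be a plaque at a point of $U_0$, and let $y\in D[2r]$ satisfy $y_1,\dots,y_n\in U_0$, where $n\ge1$. Lemma \ref{l:graph} gives successive plaques $D_j(y)$ at $y_j$. For $r/2\le s\le2r$, it shows that
\[
P_n(y,s):=\{z\in D:\|z_j-y_j\|\le s\text{ for }1\le j\le n\}
\]
is the preimage of $D_n(y)[s]$ under $g^{(n)}$, and that $\|z_j-y_j\|\le2^{j-n}s$ on this set for $0\le j\le n$. Let $\mathcal J_n$ be the Jacobian of $g^{(n)}|_D$. Summing a geometric series in Lemma \ref{l:graph}(iii) gives
\begin{equation}\label{dist}
C^{-1}\le\frac{\mathcal J_n(z)}{\mathcal J_n(y)}\le C\quad\text{for }z\in P_n(y,2r),\qquad C^{-1}\le\mathcal J_n(y)\,\vol P_n(y,s)\le C .
\end{equation}

Call points $y^i$ of this kind \emph{$n$-separated} if $\max_{1\le j\le n}\|y^i_j-y^{i'}_j\|>r$ for $i\ne i'$. The sets $P_n(y^i,r/2)$ are then disjoint, so
\begin{equation}\label{sep}
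\sum_i\mathcal J_n(y^i)^{-1}\le C\,\vol\Big(\bigcup_iP_n(y^i,r/2)\Big)\le C' .
\end{equation}
Let $A\subset D[2r]$ be a Borel set whose orbits stay in $U_0$ up to time $n$, and let $\{y^i\}$ be a maximal $n$-separated subset of $A$. The sets $P_n(y^i,r)$ cover $A$. By (\ref{dist}),
\begin{equation}\label{cover}
g^{(n)}_*(\vol|_A)\le C\sum_i\mathcal J_n(y^i)^{-1}\,\vol|_{D_n(y^i)[r]} .
\end{equation}

Let $\mathcal G$ be the set of $g$-invariant Gibbs $u$-states on $K$, which may be empty. The next lemma is classical for attractors \cite{PS,BDV}. We include a proof because $K$ need not be an attractor.

\begin{lemma}\label{l:closed}
$\mathcal G$ is convex and weakly closed. The support of each $\nu\in\mathcal G$ is a union of strong unstable manifolds.
\end{lemma}

\begin{proof}
For $x\in K$, let $m_x$ be the measure on $W(x)$ with density $(r-\|y-x\|)^+$. It depends continuously on $x$. We show that, with a constant independent of $\nu\in\mathcal G$,
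\begin{equation}\label{two}
C^{-1}\nu\le\int m_x\,\nu(dx)\le C\nu .
\end{equation}
This suffices. These inequalities define a closed convex set, and an invariant measure satisfying the first one belongs to $\mathcal G$. The second one shows that $\mathrm{supp}\,\nu$ contains $W(x)[r/2]$ for each of its points $x$. By invariance, it then contains $W^u(x)$.

The measure $\nu$ is a mixture of countable sums of measures $\varrho\,\vol|_W$, where $W$ is one of the plaques $W(x_0)$ and $\varrho\ge0$ vanishes outside $K\cap W[r]$. Take $g_j=g$ and $D=W$. For such a component, $\int m_{g^nx}\,\varrho(x)\,dx$ is the image under $g^n$ of the measure on $W$ with density
\[
T_n\varrho(y)=\int_{K\cap W[2r]}k_n(x,y)\varrho(x)\,dx,\qquad
k_n(x,y)=\mathcal J_n(y)\big(r-\|g^ny-g^nx\|\big)^+1_{P_n(x,r)}(y).
\]
The kernel vanishes if $\|x-y\|>2^{-n}r$. By (\ref{dist}), its integral in $y$ is at most $C$. Its integral in $x$ is also at most $C$, since all $x$ with $k_n(x,y)>0$ lie in one set $P_n(x',2r)$. Hence $\|(T_n\varrho-C\varrho)^+\|_{L^1}\to0$. This is immediate for continuous $\varrho$, and it follows for integrable $\varrho$ by approximation. Integrating over the components and using $g^n_*\nu=\nu$ gives the second inequality in (\ref{two}).

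It follows that $W\subset K$ for almost every non-zero component. For $y\in W[3r/2]$, integration over $x\in P_n(y,r/2)$ then gives $\int k_n(x,y)\,dx\ge C^{-1}$. So $\|(\varrho-CT_n\varrho)^+\|_{L^1}\to0$ by the same approximation. This gives the first inequality.
\end{proof}

Fix a bounded Lipschitz function $\psi$ and a number $b$ such that $\int\psi\,d\nu<b$ for all $\nu\in\mathcal G$.

\begin{lemma}\label{l:weak}
For each $c>0$ there are an integer $T$, a number $\delta\in(0,\delta_0]$ and a compact neighbourhood $U\subset U_0$ of $K$ with the following property. Let $\|g_j-g\|_{C^2}\le\delta$, and let $D$ be a plaque at a point of $U_0$. Let $y^i\in D[r]$ be $T$-separated points such that $y^i_0,\dots,y^i_T\in U$ and $\sum_{j<T}\psi(y^i_j)\ge bT$. Then $\sum_i\mathcal J_T(y^i)^{-1}\le c$.
\end{lemma}

\begin{proof}
Otherwise there is a counterexample for every large $T$, with $\delta=1/T$ and $U$ the closed $1/T$-neighbourhood of $K$. Put $A=\bigcup_iP_T(y^i,r/2)$. By (\ref{sep}), $\vol(A)\ge c/C$. Each $z\in A$ lies in $D[2r]$ and satisfies
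\[
\dist(z_j,K)\le1/T+2^{j-T}r\quad(j\le T),\qquad\sum_{j<T}\psi(z_j)\ge bT-C .
\]
In particular, its orbit stays in $U_0$ up to time $T$. Consider
\[
\nu_T=\frac1{T\,\vol(A)}\sum_{\sqrt T\le j\le T}g^{(j)}_*(\vol|_A).
\]
Any limit point $\nu$ is a $g$-invariant probability measure on $K$ with $\int\psi\,d\nu\ge b$.

By (\ref{sep}) and (\ref{cover}), $\nu_T\le\int\vol|_{D'}\,\lambda_T(dD')$. Here $\lambda_T$ is a measure on plaques, of mass at most $C/c$, and it is carried by plaques obtained from at least $\sqrt T$ applications of Lemma \ref{l:graph}. The plaques at points of $U_0$ form a compact set in the $C^1$ topology, and $D'\mapsto\vol|_{D'}$ is continuous. Passing to a subsequence, we get $\lambda_T\to\lambda$ and $\nu\le\int\vol|_{D'}\,\lambda(dD')$.

Let $D'\in\mathrm{supp}\,\lambda$. Since $\delta\to0$, for each $j$ the set $g^{-j}(D')$ lies in a plaque and has diameter at most $2^{-j}\mathrm{diam}\,D'$. If $D'$ contains a point $x\in K$, the description of $W^u(x)$ therefore gives $D'\subset W^u(x)$. The other plaques carry none of the mass of $\nu$. So $\nu\in\mathcal G$, which contradicts $\int\psi\,d\nu\ge b$.
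\end{proof}

\begin{proof}[Proof of Part (ii)]
Let $b'>b$. Take $T,\delta,U$ from Lemma \ref{l:weak}, for a value $c<1$ to be chosen below. Call the block $iT\le j<(i+1)T$ of an orbit \emph{high} if the sum of $\psi(y_j)$ over it is at least $bT$. For $I\subset\{0,\dots,n-1\}$, consider the points of $D[r]$ whose orbits stay in $U$ up to time $nT$ and have high blocks at all $i\in I$. Let $v_n(I)$ be the supremum of the volume of this set, over all plaques $D$ at points of $U_0$ and all maps $g_j$ with $\|g_j-g\|_{C^2}\le\delta$.

Apply (\ref{cover}) to this set at time $T$. Bound the sum of the weights by Lemma \ref{l:weak} if $0\in I$, and by (\ref{sep}) otherwise. With $I'=\{i-1:i\in I,\ i\ge1\}$, we obtain
\[
v_n(I)\le C_*\,c^{1_I(0)}\,v_{n-1}(I'),\qquad\text{and hence}\qquad v_n(I)\le C_*^{n+1}c^{|I|}.
\]
The constant $C_*$ does not depend on $c$ or $T$.

If $\sum_{j<nT}\psi(y_j)\ge b'nT$, then at least $\vartheta n$ blocks are high, where $\vartheta>0$ depends only on $b$, $b'$ and $\|\psi\|_\infty$. The corresponding volume in $D[r]$ is at most $2^nC_*^{n+1}c^{\vartheta n}$. Choose $c$ so that this is at most $C_*e^{-n}$. The set $U$ is covered by finitely many small balls, each foliated by pieces of flat plaques. By Fubini's theorem, the conditions
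\[
y_0,\dots,y_{nT}\in U,\qquad\sum_{j<nT}\psi(y_j)\ge b'nT
\]
define a $\tau$-thin family, with $N=nT+1$ and $A_N$ empty for other $N$. By Proposition \ref{p:comp}, almost surely on $\{\theta_n\to K\}$, each limit point $\nu$ of the empirical measures of $\{Y_{j\tau}\}$ satisfies $\int\psi\,d\nu\le b'$.

Let $\psi$ range over a countable family that is dense in $C(K)$, and let $b<b'$ be rational. Lemma \ref{l:closed} and the separation theorem show that each such $\nu$ belongs to $\mathcal G$. If $\mathcal G$ is empty, the choice $\psi=0$, $b<b'<0$ shows that $P(\theta_n\to K)=0$. The flow maps strong unstable manifolds diffeomorphically onto each other. So, by Lemma \ref{l:skel}, every $\mu\in\mathcal L$ belongs to $\mathcal G$. Lemma \ref{l:closed} gives the assertion on its support.
\end{proof}

\section{Proof of Theorems \ref{t:axiom}, \ref{t:grad}}\label{s:cons}

By Lemma \ref{l:clt}(ii) and the limit set theorem \cite[Theorem 5.7]{B99}, almost surely on $\Lambda$ the limit set of $\{\theta_n\}$ is compact, connected, invariant and contained in $\mathcal R$.

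\begin{proof}[Proof of Theorem \ref{t:axiom}]
The limit set lies in one basic set $K$. If the unstable bundle of $K$ is trivial, then $K$ is an attracting equilibrium or periodic orbit. It has a single invariant measure, and the first assertion follows.

Otherwise, let $E^+$ be the unstable bundle, and let $E^-$ be the sum of the stable bundle and the flow direction. This splitting is dominated, so every $\mu\in\mathcal L$ satisfies (\ref{pesin}). That is impossible for an equilibrium or a periodic orbit. For the other basic sets we use the theorem of Bowen and Ruelle \cite[Sections 3--5]{BR}. It states that the maximum of $\Ent(\mu)-\int\chi\,d\mu$ over the invariant measures on $K$ is at most zero, and equals zero if and only if $K$ is an attractor. In that case the maximum is attained only by the SRB measure, whose support is $K$. So $K$ is an attractor and $\mathcal L=\{\mu_K\}$. The limit set contains $\mathrm{supp}\,\mu_K$, and hence equals $K$.

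Finally, put $\bar\psi=\psi-\int\psi\,d\mu_K$, so that $\sum_{i<n}\alpha_i\bar\psi(\theta_i)=o(\gamma_n)$. If $\alpha_n=c(n+1)^{-a}$ with $a<1$, summation by parts gives $\sum_{i<n}\bar\psi(\theta_i)=o(\gamma_n/\alpha_n)=o(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:grad}]
(i) Let $\vartheta$ be a smooth function that equals $1$ near $Q$ and is supported in the interior of $Q'$. Regard $-\nabla(\vartheta f)-\vartheta\eta$ as a field on a large flat torus. For $\eta=0$ this is a gradient field. Its invariant measures are carried by equilibria, so its topological entropy is zero. Topological entropy is upper semicontinuous on $C^\infty$ diffeomorphisms \cite{Yom,New}. So, for $\eta$ in a suitable neighbourhood of zero, every invariant measure on $Q$ has entropy at most $\eps$. Now apply (\ref{yom}) along a subsequence that realizes the upper limit and on which $\mu_n$ converges.

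(ii) We use \cite[Theorem 2.1(iii)]{TD}. It states that, for analytic $f$ and noise satisfying the Kushner--Clark condition,
\[
\limsup_n\dist(\theta_n,\mathcal S)\le L_Q\big(\limsup_n\|\eta_n(\theta_n)\|\big)^{r_Q}\qquad\text{almost surely on }\Lambda_Q,
\]
with constants depending only on $f$ and $Q$. The noise condition was verified in the proof of Lemma \ref{l:clt}, since $\eps_k(\beta_k+\beta_k')\to0$. Put $\varrho=L_Q(\sup_Q\|\eta\|)^{r_Q}$. The limit set is connected. So, for small $\eps_Q$, it lies within $\varrho$ of one of the sets in Assumption \ref{a:gap}. It remains to exclude each set $K_0$ of the second kind.

Let $K$ be the largest invariant subset of $\{x\in Q:\dist(x,K_0)\le\varrho\}$. For the gradient flow, $K_0$ consists of equilibria. It is partially hyperbolic, with $E^+$ spanned by the eigenvectors of $\lambda_1,\dots,\lambda_\ell$. Extend this splitting near $K_0$, and let $\mathcal C_1$ be its cone field. Fix a large $\tau$ and put $g=\phi_\tau$.

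As $\eps_Q\to0$, we have $\sup_K\|g(x)-x\|\to0$. Also, near $K$ the derivative $Dg$ is close to $\exp(-\tau\nabla^2f)$ evaluated on $K_0$. Hence, for small $\eps_Q$, the cone criterion \cite[Appendix B]{BDV} shows that $K$ is partially hyperbolic, with expanding bundle in the interior of $\mathcal C_1$. By the mean value formula, there are also $r>0$ and $L>2$, independent of $\eta$, with the following property. If $x,y\in K$, $\|x-y\|\le r$ and $y-x\in\mathcal C_1(x)$, then
\[
g(y)-g(x)\in\mathcal C_1(g(x)),\qquad2\|y-x\|\le\|g(y)-g(x)\|\le L\|y-x\| .
\]

Suppose that $K$ contains a strong unstable manifold. Start from two nearby points on it, and iterate until their distance lies in $[r/L,r]$. The next iteration increases the distance by at least $r/L$. This is impossible once $\sup_K\|g(x)-x\|<r/(2L)$. So, for small $\eps_Q$, Theorem \ref{t:main}(ii) gives $P(\theta_n\to K)=0$.
\end{proof}

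\section{Proof of Theorem \ref{t:markov}}\label{s:pmarkov}

Put
\[
\zeta_n=\tilde H(\theta_n,Z_{n+1})-(\Pi\tilde H)(\theta_n,Z_n),\qquad
\rho_n=(\Pi\tilde H)(\theta_n,Z_n)-(\Pi\tilde H)(\theta_n,Z_{n+1}).
\]
Then $H(\theta_n,Z_{n+1})=h(\theta_n)+\zeta_n+\rho_n$, $E(\zeta_n|\F_n)=0$ and $E(\zeta_n\zeta_n^T|\F_n)=\mathsf C(\theta_n,Z_n)$.

As long as the iterates stay in a compact set $Q$, we have $Z_n\in\mathcal Z_Q$, the vectors $\zeta_n$ are bounded, and $\theta_{n+1}-\theta_n=O(\alpha_n)$. Also $\alpha_{n+1}-\alpha_n=O(\alpha_n^2)$. So, for any $U$ that is bounded and Lipschitz in $\theta$, summation by parts gives
\begin{equation}\label{tel}
\max_{n\le j<a(n,t)}\Big\|\sum_{i=n}^j\alpha_i\big(U(\theta_i,Z_i)-U(\theta_i,Z_{i+1})\big)\Big\|=O(\alpha_n).
\end{equation}
Taking $U=\Pi\tilde H$ proves (\ref{rem}). Next,
\[
\mathsf C(\theta_i,Z_i)-\Gamma(\theta_i)=\big[\tilde{\mathsf C}(\theta_i,Z_i)-\tilde{\mathsf C}(\theta_i,Z_{i+1})\big]+\big[\tilde{\mathsf C}(\theta_i,Z_{i+1})-(\Pi\tilde{\mathsf C})(\theta_i,Z_i)\big].
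\]
The first bracket is covered by (\ref{tel}). The second, stopped when the iterates leave $Q$, is a bounded martingale difference. Its weighted window sums tend to zero almost surely, by the argument used for $\eps_k\beta_k$ in Lemma \ref{l:clt}. This proves (\ref{cov}). \qed

\section{Proof of Theorem \ref{t:rl} and Proposition \ref{p:trap}}\label{s:pex}

\begin{proof}[Proof of Theorem \ref{t:rl}]
Write $v=(x,y)$. Let $R_\theta$ and $\nu_\theta$ be the transition matrix and the invariant vector of the state-action chain. Let $e$ be the vector of ones, and put $\tilde R_\theta=R_\theta-e\nu_\theta^T$. By Assumption \ref{a:rl}, $\tilde R_\theta$ has spectral radius less than one.

First let $\varsigma=0$. Then (\ref{pg}) has the form (\ref{malg}), with $z=(v,w)$, $H=-c(v)w$ and
\[
(\Pi U)(\theta,v,w)=\sum_{v'}R_\theta(v,v')\,U\big(\theta,v',\lambda w+s_\theta(v')\big).
\]
Assumption \ref{a:m1} holds with $\mathcal Z_Q=\{\|w\|\le\|w_0\|+(1-\lambda)^{-1}\sup_{\theta\in Q,v}\|s_\theta(v)\|\}$.

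For $i=1,2$, let $\mathcal V_i$ be the finite-dimensional space of functions of $(v,w)$ that are polynomials of degree at most $i$ in $w$. The operator $\Pi_\theta$ preserves both spaces and is analytic in $\theta$. On $\mathcal V_2$ it is block triangular with respect to the degree. Its diagonal blocks are $R_\theta$ and copies of $\lambda R_\theta$ and $\lambda^2R_\theta$. So $1$ is a simple eigenvalue, and the others lie in the open unit disc. The spectral projection $\Pi_\theta^\infty$ onto the constants is therefore analytic in $\theta$, and so is the solution $\tilde U=(I-\Pi_\theta+\Pi_\theta^\infty)^{-1}U$ of the Poisson equation. The components of $H$ and $\tilde H$ lie in $\mathcal V_1$, and those of $\mathsf C$ lie in $\mathcal V_2$. Hence $H$ and $\mathsf C$ are regular, with analytic means.

If $\varsigma>0$, the proof of Theorem \ref{t:markov} applies with $-\varsigma u_{n+1}$ added to $\zeta_n$ and $\varsigma^2I$ added to $\Gamma$. In both cases Assumptions \ref{a:noise} and \ref{a:cinf} hold.

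Let $S_j$ be the diagonal matrix formed from the $j$-th component of $s_\theta$. Then $\partial_jR_\theta=R_\theta S_j$ and $\nu_\theta^TS_je=0$. Differentiating $\nu_\theta^TR_\theta=\nu_\theta^T$ and $f=\nu_\theta^Tc$ gives
\[
\partial_jf=\nu_\theta^TS_j(I-\tilde R_\theta)^{-1}c .
\]
The stationary mean of the $j$-th component of $c(v)w$ is
\[
\sum_{i\ge0}\lambda^i\nu_\theta^TS_jR_\theta^ic=\nu_\theta^TS_j(I-\lambda\tilde R_\theta)^{-1}c .
\]
So the bias is jointly analytic in $\theta$ and $\lambda\in[0,1]$, and it vanishes at $\lambda=1$. Hence $\|\eta\|_{C^1(Q')}\le C(1-\lambda)$, and Theorem \ref{t:grad}(ii) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:trap}]
On $K$ the gradient vanishes, and $2b(u_1)$ and $2b(-u_1)$ are eigenvalues of the Hessian. Since $b\le-1$ on $[0,1]$, we have $\lambda_1\le-2$.

For the field $-\nabla f-\eta$, the circle $K$ is a periodic orbit with angular speed $\eps$. The linearization transverse to it is diagonal, with rates $-8$, $-2b(\cos\eps t)$ and $-2b(-\cos\eps t)$. Their time averages are $-8$, $-2$ and $-2$. So $K$ is exponentially stable.

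For large $n$, with probability at least $1/2$, the weighted noise sums over all later windows are as small as we wish and tend to zero. This event is independent of $\theta_n$. On it, iterates started at time $n$ in a sufficiently small fixed neighbourhood of $K$ stay in the basin of $K$ and converge to $K$; compare \cite[Theorem 7.3]{B99}. Since $\theta_n$ has an everywhere positive density, $P(\theta_n\to K)>0$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BB} J. Baxter and P. L. Bartlett, Infinite-horizon policy-gradient estimation, \emph{J. Artificial Intelligence Res.} 15 (2001), 319--350.

\bibitem{B96} M. Bena\"im, A dynamical system approach to stochastic approximations, \emph{SIAM J. Control Optim.} 34 (1996), 437--472.

\bibitem{B98} M. Bena\"im, Recursive algorithms, urn processes and chaining number of chain recurrent sets, \emph{Ergodic Theory Dynam. Systems} 18 (1998), 53--87.

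\bibitem{B99} M. Bena\"im, Dynamics of stochastic approximation algorithms, \emph{S\'eminaire de Probabilit\'es XXXIII}, Lecture Notes in Math. 1709, Springer, 1999, 1--68.

\bibitem{BF} M. Bena\"im and M. Faure, Stochastic approximation, cooperative dynamics and supermodular games, \emph{Ann. Appl. Probab.} 22 (2012), 2133--2164.

\bibitem{BH} M. Bena\"im and M. W. Hirsch, Dynamics of Morse--Smale urn processes, \emph{Ergodic Theory Dynam. Systems} 15 (1995), 1005--1030.

\bibitem{BS} M. Bena\"im and S. J. Schreiber, Ergodic properties of weak asymptotic pseudotrajectories for semiflows, \emph{J. Dynam. Differential Equations} 12 (2000), 579--598.

\bibitem{BMP} A. Benveniste, M. M\'etivier and P. Priouret, \emph{Adaptive Algorithms and Stochastic Approximations}, Springer, 1990.

\bibitem{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Dynamics Beyond Uniform Hyperbolicity}, Springer, 2005.

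\bibitem{BR} R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows, \emph{Invent. Math.} 29 (1975), 181--202.

\bibitem{BD} O. Brandi\`ere and M. Duflo, Les algorithmes stochastiques contournent-ils les pi\`eges?, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 32 (1996), 395--427.

\bibitem{Bur} D. Burguet, Entropy of physical measures for $C^\infty$ dynamical systems, \emph{Comm. Math. Phys.} 375 (2020), 1201--1222.

\bibitem{CCE} E. Catsigeras, M. Cerminara and H. Enrich, The Pesin entropy formula for $C^1$ diffeomorphisms with dominated splitting, \emph{Ergodic Theory Dynam. Systems} 35 (2015), 737--761.

\bibitem{CY} W. Cowieson and L.-S. Young, SRB measures as zero-noise limits, \emph{Ergodic Theory Dynam. Systems} 25 (2005), 1115--1138.

\bibitem{CYZ} S. Crovisier, D. Yang and J. Zhang, Empirical measures of partially hyperbolic attractors, \emph{Comm. Math. Phys.} 375 (2020), 725--764.

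\bibitem{Dol} D. Dolgopyat, Limit theorems for partially hyperbolic systems, \emph{Trans. Amer. Math. Soc.} 356 (2004), 1637--1689.

\bibitem{Gro} M. Gromov, Entropy, homology and semialgebraic geometry, \emph{Ast\'erisque} 145--146 (1987), 225--240.

\bibitem{HPS} M. W. Hirsch, C. C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{Kat} D. Katselis, Occupation measures in the ODE method: Wasserstein convergence and rates, arXiv:2611.05921, 2026.

\bibitem{Kif} Y. Kifer, \emph{Random Perturbations of Dynamical Systems}, Birkh\"auser, 1988.

\bibitem{LY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms, Part I, \emph{Ann. of Math.} 122 (1985), 509--539.

\bibitem{New} S. E. Newhouse, Continuity properties of entropy, \emph{Ann. of Math.} 129 (1989), 215--235.

\bibitem{Pem} R. Pemantle, Nonconvergence to unstable points in urn models and stochastic approximations, \emph{Ann. Probab.} 18 (1990), 698--712.

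\bibitem{PS} Ya. B. Pesin and Ya. G. Sinai, Gibbs measures for partially hyperbolic attractors, \emph{Ergodic Theory Dynam. Systems} 2 (1982), 417--438.

\bibitem{QMMZ} J. Qiu, B. Ma, A. Milzarek and J. Zhang, Stochastic saddle avoidance beyond unit excitation and smoothness: a pathwise Lyapunov--Perron framework, arXiv:2608.03001, 2026.

\bibitem{RT} O. Raimond and P. Tarr\`es, Non-convergence to unstable equilibriums for continuous-time and discrete-time stochastic processes, arXiv:2311.02978, 2023.

\bibitem{TD} V. B. Tadi\'c and A. Doucet, Asymptotic bias of stochastic gradient search, \emph{Ann. Appl. Probab.} 27 (2017), 3255--3304; arXiv:1709.00291.

\bibitem{Tuc} W. Tucker, A rigorous ODE solver and Smale's 14th problem, \emph{Found. Comput. Math.} 2 (2002), 53--117.

\bibitem{Wal} P. Walters, \emph{An Introduction to Ergodic Theory}, Springer, 1982.

\bibitem{Yom} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987), 285--300.

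\end{thebibliography}

\end{document}
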